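\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\bc}{\beta_{\mathrm c}}
\newcommand{\trel}{t_{\mathrm{rel}}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\sd}{\mathbin{\triangle}}

\title{The dynamic critical exponent of the Swendsen--Wang algorithm\\
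for high-dimensional Ising models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the dynamic critical exponent of the Swendsen--Wang algorithm
for the nearest-neighbor Ising model in sufficiently high dimensions.
Consider the zero-field model on the torus $(\Z/L\Z)^d$, with $L$ even, at the
critical inverse temperature $\bc$ of $\Z^d$. Let $\trel$ be the inverse
spectral gap of the Swendsen--Wang chain. For every fixed sufficiently large
$d$, we prove that
\[
 c_d\,L^{d/4}(\log L)^{-1/2}\leq\trel\leq C_d\,L^{d/4}(\log L)^{1/2}.
\]
The exponent is therefore $d/4$, as predicted by mean-field theory. In terms
of the volume it is $1/4$, the value that Peres conjectured to be the largest
possible on any graph. The upper bound holds uniformly for
$\bc/2\leq\beta\leq\bc$.
\end{abstract}

\section{Introduction}\label{sec:intro}

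This paper concerns the speed of the Swendsen--Wang algorithm at the critical
point of the Ising model. The algorithm was introduced by \citet{SW87} to
reduce critical slowing down, and the slowing down that remains is measured by
its dynamic critical exponent. We compute this exponent on high-dimensional
tori.

\subsection{Model and notation}

Let $L\geq4$ be even, let $\T=(\Z/L\Z)^d$, and let $N=L^d$. For
$U\subseteq\T$, $\beta\geq0$ and $h:U\to[0,\infty)$, write
$\langle\cdot\rangle_{U,\beta,h}$ for expectation under the measure on
$\{-1,+1\}^U$ with weights
\[
 \exp\Bigl\{\beta\sum_{x\sim y}\sigma_x\sigma_y+\sum_xh_x\sigma_x\Bigr\}.
\]
The first sum is over the edges of $\T$ with both endpoints in $U$. The
measure with $U=\T$ and $h=0$ is denoted by $\mu_\beta$. The total spin is
$M=\sum_x\sigma_x$, and $\bc$ is the critical inverse temperature of $\Z^d$.

Set $p=1-e^{-2\beta}$. Given $\sigma$, declare each edge with equal endpoint
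spins open with probability $p$, independently, and close all other edges.
Let $\omega$ be the set of open edges. Its connected components, including
isolated vertices, are called clusters. One step of the Swendsen--Wang chain
samples $\omega$ and then gives each cluster $\cC$ an independent uniform sign
$\varepsilon_\cC$.

When $\sigma\sim\mu_\beta$, the pair $(\sigma,\omega)$ is the coupling of
\citet{ES88}. We write $\Pp$ and $\E$ for its law and expectation. The law of
$\omega$ is the FK measure, and given $\omega$ the cluster signs are
independent and uniform. The transition operator is thus
$Pf=\E[\E(f\mid\omega)\mid\sigma]$. It is self-adjoint and nonnegative in
$L^2(\mu_\beta)$. Its Dirichlet form and relaxation time are
\begin{equation}\label{eq:trel}
 \cE(f)=\E\Var(f\mid\omega),\qquad
 \trel(L,\beta)=\sup_{f\text{ nonconstant}}\frac{\Var(f)}{\cE(f)}.
\end{equation}
The dynamic critical exponent is
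\begin{equation}\label{eq:z}
 z_{\mathrm{SW}}=\lim_{L\to\infty,\ L\text{ even}}
 \frac{\log\trel(L,\bc)}{\log L},
\end{equation}
provided that the limit exists. The letters $c$ and $C$ denote positive
constants that depend only on $d$ and may change from line to line.

\subsection{Previous results}

\citet{RTK89} and \citet{PBKD96} predicted that the critical relaxation time
of a mean-field system with $N$ spins has order $N^{1/4}$. The same value
follows from the empirical rule of \citet{CB92}, according to which this time
scales like the inverse of the absolute magnetization per site. Periodic
systems above four dimensions are expected to obey mean-field finite-size
scaling \citep{BZ85}. In high dimensions the prediction is therefore
\begin{equation}\label{eq:prediction}
 z_{\mathrm{SW}}=d/4.
\end{equation}
On the complete graph, \citet{LNNP14} proved that the critical mixing time has
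order $N^{1/4}$. Peres conjectured that $O(N^{1/4})$ steps suffice on every
graph at every temperature; see \citet{GJ18}. The analysis on the complete
graph uses the fact that the total spin is itself a Markov chain, which is not
the case on a lattice.

\paragraph{Upper bounds.}
Under strong spatial mixing the relaxation time is bounded \citep{BCSV19}, but
this assumption fails at $\bc$. A polynomial bound at the critical point of
$\Z^2$ follows from \citet{LS12} and \citet{Ull13}. \citet{GJ18} proved a
polynomial bound on all graphs. Recently, \citet{FGZ26} improved the analysis
of the single-edge FK dynamics. Their result and the comparison theorem of
\citet{Ull14} give
\[
 \trel(L,\bc)\leq CN^2.
\]

\paragraph{Lower bounds.}
\citet{LiSokal89} bounded the relaxation time from below by a multiple of the
specific heat. In high dimensions the specific heat is bounded, so this gives
no growth in $L$. On random cubic graphs at the tree threshold, a polynomial
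lower bound was obtained by \citet{Miao26}.

\medskip
On the high-dimensional torus, these results leave open the whole range of
exponents between $0$ and $2d$.

\subsection{Our contributions}

We prove \eqref{eq:prediction} for all sufficiently large $d$. More precisely,
we determine $\trel(L,\bc)$ to within a factor $C\sqrt{\log N}$ on either side
of $N^{1/4}$; see Theorems~\ref{thm:upper} and~\ref{thm:lower}.

The main result is the upper bound. Given $\omega$, a function $f$ of the
spins is a function of independent cluster signs, and it remains to control
the fluctuations of $\E(f\mid\omega)$. We reveal the clusters edge by edge and
bound each martingale increment by the effect of merging two clusters. Exploring
a cluster then has a cost that depends on the susceptibility of the unexplored
region. The cost is summable because deleting $k$ well-spread vertices lowers
the critical susceptibility to about $N/k$. The main contribution comes from
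the first $N^{1/2}$ steps, each of which costs at most about $N^{-1/4}$.

Section~\ref{sec:main} gives the statements. Section~\ref{sec:finite} proves
two estimates that hold on every finite graph. Section~\ref{sec:proofs}
combines them with static estimates on the torus.

\section{Main results}\label{sec:main}

In this section, $d_0$ is a sufficiently large absolute constant.

\begin{theorem}\label{thm:upper}
Fix $d\geq d_0$. There exists $C_d<\infty$ such that, for every even $L\geq4$
and every $\bc/2\leq\beta\leq\bc$,
\[
 \trel(L,\beta)\leq C_d\,N^{1/4}(\log N)^{1/2}.
\]
\end{theorem}

At the critical point, the power of $N$ cannot be improved.

\begin{theorem}\label{thm:lower}
Fix $d\geq d_0$. There exists $c_d>0$ such that, for every even $L\geq4$,
\[
 \trel(L,\bc)\geq c_d\,N^{1/4}(\log N)^{-1/2}.
\]
\end{theorem}

\begin{corollary}
For every $d\geq d_0$, the limit \eqref{eq:z} exists and $z_{\mathrm{SW}}=d/4$.
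\end{corollary}

\begin{remark}[Comparison with single-spin updates]
For heat-bath dynamics in which each spin is updated at rate one, the test
function $M$ and \eqref{eq:critical} below show that the critical relaxation
time is at least $cN^{1/2}$. The Swendsen--Wang algorithm therefore reduces
the dynamic exponent by a factor of at least two.
\end{remark}

\begin{remark}[Scope]
Theorem~\ref{thm:upper} bounds the full spectral gap. It follows that, from
any initial law with density at most $A$ with respect to $\mu_\beta$, the
total variation distance is at most $\epsilon$ after
$CN^{1/4}(\log N)^{1/2}\log(2A/\epsilon)$ steps. We do not prove this rate from
the worst initial configuration, nor Peres's conjecture for general graphs. We
have not optimized $d_0$, and we expect that the logarithms in both theorems
can be removed.
\end{remark}

\section{Finite-graph estimates for the cluster of a vertex}\label{sec:finite}

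In this section we consider the zero-field Edwards--Sokal coupling on a finite
loopless multigraph, with coupling $\beta>0$ on every edge. Fix a vertex $o$.
Let $\cK$ be its cluster and let $\mathsf A$ be the set of edges incident to
$o$. For $a\in\mathsf A$, let $x_a$ be the other endpoint of $a$, and let
$\omega_a$ be the indicator that $a$ is open. Let $\partial\cK$ be the set of
edges with exactly one endpoint in $\cK$. For $e\in\partial\cK$, let $v_e$ be
the endpoint outside $\cK$. Recall that
$\Pp(v\in\cK)=\E[\sigma_o\sigma_v]$.

\subsection{Covariance with a single edge}

For a function $F$ of $\omega$, set
$\nabla_eF(\omega)=F(\omega\cup\{e\})-F(\omega)$. The proof of the next lemma
switches a path between two subgraphs, a method due to \citet{JS93} and used
for FK measures by \citet{GJ18} and \citet{FGZ26}. Here the paths for the
different edges $a$ are chosen jointly, which gives the pointwise bound
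\eqref{eq:column} on the sum over $a$.

\begin{lemma}[Covariance bound]\label{lem:flow}
There are nonnegative weights $w_a(e)=w_a(e,\omega)$, for $a\in\mathsf A$ and
$e\in\partial\cK$, such that
\begin{equation}\label{eq:column}
 \sum_{a\in\mathsf A}w_a(e,\omega)\leq2\,\E[\sigma_o\sigma_v]
 \qquad\text{whenever }v_e=v,
\end{equation}
and such that every function $F$ of the partition into clusters satisfies
\begin{equation}\label{eq:flow}
 |\Cov(F,\omega_a)|\leq\E\sum_{e\in\partial\cK}w_a(e)\,|\nabla_eF|.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:flow}]
Write $x=x_a$. The variable $F(\omega\cup\{a\})$ does not depend on
$\omega_a$. Conditioning first on $\sigma$ and then on $\omega$ gives
\[
 \E[F\omega_a]=p\,\E\bigl[F(\omega\cup\{a\})\one_{\{\sigma_o=\sigma_x\}}\bigr]
 =\frac p2\,\E\bigl[(F+\nabla_aF)(1+\one_{\{x\in\cK\}})\bigr].
\]
Since $\nabla_aF=0$ when $x\in\cK$, we obtain
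\begin{equation}\label{eq:cov-split}
 \Cov(F,\omega_a)=\frac p2\Bigl(\E\nabla_aF+\Cov(F,\one_{\{x\in\cK\}})\Bigr).
\end{equation}

\emph{Even subgraphs.}
Let $\lambda=\tanh\beta$. For an edge set $\eta$, let $\operatorname{odd}(\eta)$
be its set of odd-degree vertices. For a vertex $u$, let $\Omega_u$ be the
family of edge sets with $\operatorname{odd}(\eta)=\{o\}\sd\{u\}$, and put
$Z=\sum_{\eta\in\Omega_o}\lambda^{|\eta|}$. Let $\mathsf B$ contain each edge
independently with probability $\lambda$. For $\eta\in\Omega_u$, define
\[
 \nu_u(\eta,\omega)=Z^{-1}\lambda^{|\eta|}\Pp(\eta\cup\mathsf B=\omega),
 \qquad \bar F(\eta)=\E F(\eta\cup\mathsf B).
\]
As in \citet{GrJa09},
\begin{equation}\label{eq:GJ}
 \sum_{\eta\in\Omega_u}\nu_u(\eta,\omega)=\Pp(\omega)\one_{\{u\in\cK\}}.
\end{equation}
Indeed, $\nu_u(\eta,\omega)$ is proportional to
$(\lambda/(1-\lambda))^{|\omega|}\one_{\{\eta\subseteq\omega\}}$. If $\omega$
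has $k$ clusters on $n$ vertices, it contains
$2^{|\omega|-n+k}\one_{\{u\in\cK\}}$ members of $\Omega_u$. Finally,
$2\lambda/(1-\lambda)=p/(1-p)$, which gives the FK weight.

\emph{Choice of paths.}
For each $S\in\Omega_o$, fix a decomposition of $S$ into edge-disjoint simple
cycles. If $a\in S$, let $\gamma(a,S)$ be the cycle containing $a$, with $a$
removed. If $a\notin S$, let $\gamma(a,S)=\{a\}$. In both cases $\gamma(a,S)$
is a simple path from $o$ to $x_a$ contained in $S\sd\{a\}$. A simple cycle
has at most two edges at $o$. Hence, for every $S$ and every edge $e$,
\begin{equation}\label{eq:two}
 \#\{a\in\mathsf A:e\in\gamma(a,S)\}\leq2.
\end{equation}

\emph{Switching.}
For $(\eta,\xi)\in\Omega_o\times\Omega_x$, let
$\gamma=\gamma(a,\eta\sd\xi\sd\{a\})\subseteq\eta\sd\xi$. The map
$(\eta,\xi)\mapsto(\eta\sd\gamma,\xi\sd\gamma)$ is a bijection onto
$\Omega_x\times\Omega_o$ and preserves $|\eta|+|\xi|$. By \eqref{eq:GJ},
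\begin{equation}\label{eq:switch}
 \Cov(F,\one_{\{x\in\cK\}})=Z^{-2}\sum_{(\eta,\xi)\in\Omega_o\times\Omega_x}
 \lambda^{|\eta|+|\xi|}\bigl(\bar F(\eta\sd\gamma)-\bar F(\eta)\bigr).
\end{equation}
Switch the edges of $\gamma$ one at a time, starting from $o$. Consider the
step at which $e$ moves from one set to the other. Let $(\eta',\xi')$ be the
current pair with $e$ removed, and put $\zeta=\xi'\sd\{a\}$. The endpoints of
$e$ can be named $u,v$ so that $\eta'\in\Omega_u$ and $\zeta\in\Omega_v$. This
step changes $\bar F$ by at most $\E|\nabla_eF(\eta'\cup\mathsf B)|$. Moreover,
\[
 \lambda^{|\eta|+|\xi|}\leq\lambda^{|\eta'|+|\zeta|},\qquad
 \eta\sd\xi\sd\{a\}=\eta'\sd\zeta\sd\{e\}.
\]
For fixed $a$, the triple $(e,\eta',\zeta)$ determines $\gamma$, and hence
determines $(\eta,\xi)$. The absolute value of \eqref{eq:switch} is therefore
at most
\[
 \sum_{e=(u,v)}\ \sum_{\eta'\in\Omega_u}\sum_\omega
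 \nu_u(\eta',\omega)\,\kappa_a(e,\eta')\,|\nabla_eF(\omega)|,
\]
where the first sum is over oriented edges and
\[
 \kappa_a(e,\eta')=Z^{-1}\sum_{\zeta\in\Omega_v}\lambda^{|\zeta|}
 \one_{\{e\in\gamma(a,\eta'\sd\zeta\sd\{e\})\}}.
\]
A nonzero term has $u\in\cK$ by \eqref{eq:GJ}, and then $v\notin\cK$ because
$\nabla_eF\ne0$. By \eqref{eq:two},
$\sum_a\kappa_a(e,\eta')\leq2\E[\sigma_o\sigma_v]$.

For $e\in\partial\cK$, oriented away from $\cK$, let $\bar\kappa_a(e,\omega)$
be the conditional average of $\kappa_a(e,\eta')$ under $\nu_u$ given
$\omega$. Set $w_a(e)=\frac p2(\one_{\{e=a\}}+\bar\kappa_a(e,\omega))$. Then
\eqref{eq:flow} follows from \eqref{eq:cov-split} and \eqref{eq:GJ}. If
$e\in\mathsf A$, then $p/2\leq\lambda\leq\E[\sigma_o\sigma_v]$. Together with
$p\leq1$, this gives \eqref{eq:column}.
\end{proof}

\subsection{Contacts between clusters}

For $e\in\partial\cK$, let $j(e)$ be the number of edges that join $\cK$ to
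the cluster of $v_e$. We estimate these numbers with an exploration
martingale, in the spirit of \citet{AKN87}.

\begin{lemma}[Contact bound]\label{lem:contact}
Let $n(\cK)$ be the number of edges with at least one endpoint in $\cK$. Then
\[
 \E\sum_{e\in\partial\cK}j(e)\leq p^{-2}\,\E\,n(\cK).
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:contact}]
Explore $\cK$ from $o$. At step $i$, reveal the first unrevealed edge $e_i$
that joins a discovered vertex to an undiscovered vertex $y_i$. There are at
most $n(\cK)$ steps. Given $\sigma$, the sum
\[
 Y=\sum_i\Bigl(\omega_{e_i}-\frac p2(1+\sigma_o\sigma_{y_i})\Bigr)
\]
is a sum of martingale differences with conditional variances at most $1/4$.
Hence $\E Y^2\leq\E\,n(\cK)/4$.

Now condition on $\omega$ instead. For a cluster $\cC\ne\cK$, let $j(\cC)$ be
the number of edges between $\cK$ and $\cC$. Each of them is revealed exactly
once, so $Y$ equals a constant minus
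$\frac p2\sum_{\cC\neq\cK}j(\cC)\varepsilon_\cK\varepsilon_\cC$. Therefore
$\E(Y^2\mid\omega)\geq\frac{p^2}4\sum_{\cC\ne\cK}j(\cC)^2
=\frac{p^2}4\sum_{e\in\partial\cK}j(e)$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

From now on $d\geq d_0\geq100$. By adjusting the constants, we may assume that
$L$ is large in terms of $d$. We first state three static estimates and deduce
the theorems from them. The estimates are proved in Section~\ref{sec:static}.

\subsection{Reduction to static estimates}

Let $G_{U,\beta}(x,y)=\langle\sigma_x\sigma_y\rangle_{U,\beta,0}$, extended by
zero to a matrix indexed by $\T$. Write
\[
 G_U=G_{U,\bc},\qquad \chi(U)=\max_x\sum_yG_U(x,y),\qquad
 \chi_\beta=\sum_yG_{\T,\beta}(0,y).
\]
For a field $h\geq0$ on $U$, let $m_x=\langle\sigma_x\rangle_{U,\bc,h}$,
extended by zero, and let $\bar m=N^{-1}\sum_xm_x$. Set
$g(x,y)=(1+|x-y|)^{2-d}$, where $|x-y|$ is the graph distance on $\T$. The row
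sums of $g$ are at most $CL^2$. The operator norm on $\ell^2(\T)$ is denoted
by $\|\cdot\|$.

By the Griffiths inequalities, correlations increase with the couplings and
the fields. By the GHS inequality \citep{GHS70}, spin covariances decrease as
nonnegative fields increase. Consequently, for $\beta\leq\bc$,
$0\leq h'\leq h$ and $\psi\geq0$,
\begin{equation}\label{eq:GHS}
 m\leq G_Uh,\qquad
 \log\langle e^{\psi\cdot\sigma}\rangle_{U,\beta,h'}
 \leq\psi\cdot m+\tfrac12\,\psi\cdot G_U\psi.
\end{equation}

\begin{proposition}[Critical bounds]\label{prop:critical}
For $\beta<\bc$ and $s\geq0$,
\begin{gather}
 d(\bc-\beta)\chi_\beta\leq1,\label{eq:amplitude}\\
 cN^{1/2}\leq\chi(\T)\leq CN^{1/2},\qquad
 \sum_yG_\T(0,y)^2\leq C,\qquad
 \log\langle e^{sM}\rangle_{\T,\bc,0}\leq CNs^{4/3}.\label{eq:critical}
\end{gather}
For every $U\subseteq\T$ and every field $h\geq0$ on $U$,
\begin{equation}\label{eq:cube}
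 \bar m\leq C(\|h\|_1/N)^{1/3}.
\end{equation}
\end{proposition}

\begin{proposition}[Local and constant parts]\label{prop:smooth}
There is a symmetric matrix $\Gamma$ with nonnegative entries and row sums at
most $CL^3$ such that, for every $U\subseteq\T$ and every $h\geq0$,
\begin{equation}\label{eq:smooth}
 m_x\leq(\Gamma h)_x+C\bar m,\qquad
 G_U(x,y)\leq\Gamma(x,y)+\frac{C\chi(U)}N,\qquad
 \chi(U)\leq C(L^3+\|G_U\|).
\end{equation}
\end{proposition}

\begin{proposition}[Susceptibility after deletion]\label{prop:delete}
Let $A\subseteq\T$ be nonempty, and suppose that $\sum_{y\in A}g(x,y)\leq K$
for every $x\in A$. Then
\[
 \chi(\T\setminus A)\leq C\bigl(L^3+KN/|A|\bigr).
\]
\end{proposition}

We record three consequences. First, $K=CL^2$ is always allowed, so
\begin{equation}\label{eq:crude}
 \chi(U)\leq CL^3N/|\T\setminus U|\qquad(U\ne\T).
\end{equation}
Second, at most $2d|\T\setminus U|$ edges leave $U$. Hence \eqref{eq:smooth}
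and \eqref{eq:crude} give
\begin{equation}\label{eq:phi}
 \sum_{y\in U}\ \sum_{z\notin U:\,z\sim y}G_U(v,y)\leq CL^3\qquad(v\in U).
\end{equation}
Third, let $\psi=g(x,\cdot)$. Its $\ell^{4/3}$ norm is bounded because $d>8$.
Young's inequality and \eqref{eq:critical} give
\begin{equation}\label{eq:gGg}
 \psi\cdot G_U\psi\leq\|G_\T(0,\cdot)\|_2\,\|\psi\|_{4/3}^2\leq C.
\end{equation}

\subsection{Upper bound}

Fix $\bc/2\leq\beta\leq\bc$.

\subsubsection{The exploration and its cost}

We reveal the clusters of $\omega$ one after another. The exploration keeps a
set $U$ of unvisited vertices, initially $\T$, and a current set $X$,
initially empty. An edge is \emph{active} if it joins $X$ to $U$ and has not
been revealed. While $U$ is nonempty, we proceed as follows.
\begin{enumerate}
\item If there is no active edge, remove the first vertex from $U$ and let $X$
consist of this vertex alone.
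\item Otherwise, choose an active edge at random and reveal it. If it is open,
move its endpoint in $U$ to $X$.
\end{enumerate}
Only operations of the second type are counted as steps, so there are at most
$dN$ steps. At the end, the partition into clusters is known.

Let $\mathcal F_t$ be the history just before the edge $a_t$ of step $t$ is
chosen. A subscript $t$ on $\Pp$, $\E$, $\Var$ or $\Cov$ denotes conditioning on
$\mathcal F_t$. Given $\mathcal F_t$, the edge $a_t$ is independent of $\omega$
and has a law $q_t$ that will be specified later. Let $U_t$, $X_t$ and
$\mathsf A_t$ be the unvisited set, the current set and the set of active
edges at that time. Let $H_t=|\mathsf A_t|$, and let $\cK_t$ be the cluster of
$\omega$ containing $X_t$.

The set $X_t$ is connected by revealed open edges, and the completed clusters
are cut off by revealed closed edges. Thus, given $\mathcal F_t$, the active
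edges and the edges inside $U_t$ have the FK law of the multigraph obtained by
contracting $X_t$ to a vertex $o$. Section~\ref{sec:finite} applies to this
multigraph.

Let $h_t(x)$ be $\bc$ times the number of active edges at $x\in U_t$. Let
$m^t$ and $\bar m_t$ be the quantities $m$ and $\bar m$ for $(U_t,h_t)$. Then
$\Pp_t(v\in\cK_t)\leq m^t_v$ for $v\in U_t$. Define the cost of step $t$ and
the remaining cost of the current cluster by
\[
 \theta_t=\frac{N\bar m_t^3}{H_t^2},\qquad
 \Theta_t=\sum_{s\geq t:\ \cK_s=\cK_t}\theta_s.
\]
The next lemma holds after every possible history. This uniformity is what
allows us to treat arbitrary functions in \eqref{eq:trel}, including those
supported on rare configurations.

\begin{lemma}[Remaining cost]\label{lem:cost}
There is $C<\infty$ such that $\tau=CN^{1/4}(\log N)^{1/2}$ satisfies
\[
 \Pp_t(\Theta_t>\tau)\leq N^{-3}
\]
at every step $t$, for any choice of the laws $q_s$.
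\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:cost}]
By \eqref{eq:cube}, $\theta_s\leq C/H_s$. By \eqref{eq:GHS},
$\bar m_s\leq CH_s\chi(U_s)/N$, and hence $\theta_s\leq CH_s\chi(U_s)^3/N^2$.
Taking the geometric mean of these bounds, we find
\begin{equation}\label{eq:theta}
 \theta_s\leq C\min\bigl\{H_s^{-1},\ \chi(U_s)^{3/2}/N\bigr\}.
\end{equation}
We consider only steps $s\geq t$ with $\cK_s=\cK_t$. Let $s_0$ be the first of
them with $H_s\leq N^{2/5}$, and set $s_0=\infty$ if there is none.

\emph{Steps before $s_0$.}
At most $2dn$ steps have $|X_s|\leq n$. Those with $|X_s|\leq N^{3/5}$
therefore contribute at most $CN^{1/5}$. By \eqref{eq:crude} and
\eqref{eq:theta}, the steps with $n<|X_s|\leq2n$ contribute at most
$CL^{9/2}(N/n)^{1/2}$. Summing over $n=2^iN^{3/5}$, $i\geq0$, gives a total of
at most $CL^{9/2}N^{1/5}\leq CN^{1/4}$.

\emph{The rest of the cluster is well spread.}
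Suppose that $s_0<\infty$, and condition on $\mathcal F_{s_0}$. Set
\[
 Y=\cK_t\cap U_{s_0},\qquad B=\{x:(g\Gamma h_{s_0})_x>1\}.
\]
Then $|B|\leq CL^5N^{2/5}\leq N^{1/2}$. For $x\notin B$, \eqref{eq:smooth} and
\eqref{eq:cube} give $(gm^{s_0})_x\leq1+CL^2N^{-1/5}\leq2$.

In the contracted multigraph, fix $\sigma_o=+1$. The conditional mean of
$\psi\cdot\sigma$ given the edges is then $\sum_{y\in Y}\psi_y$. Apply
Jensen's inequality, \eqref{eq:GHS} and \eqref{eq:gGg} with
$\psi=r\,g(x,\cdot)$ on $U_{s_0}$. For $x\notin B$ and $r\geq0$, this yields
\[
 \E_{s_0}\exp\Bigl\{r\sum_{y\in Y}g(x,y)\Bigr\}\leq e^{2r+Cr^2}.
\]
Take $K=C(\log N)^{1/2}\geq2$ with $C$ large. With conditional probability at
least $1-N^{-3}$,
\begin{equation}\label{eq:spread}
 \sum_{y\in Y}g(x,y)\leq K\qquad\text{for all }x\notin B.
\end{equation}

\emph{Steps from $s_0$ on.}
Assume \eqref{eq:spread}, and let $k_s=|U_{s_0}\setminus U_s|$. At most
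$N^{2/5}+2dk$ of these steps have $k_s\leq k$. By \eqref{eq:critical} and
\eqref{eq:theta}, every step costs at most $CN^{-1/4}$. The steps with
$k_s\leq KN^{1/2}$ thus contribute at most $CKN^{1/4}$.

If $k_s>KN^{1/2}$, then $A=(U_{s_0}\setminus U_s)\setminus B$ is a subset of
$Y$ with at least $k_s/2$ elements. Since $U_s\subseteq\T\setminus A$,
Proposition~\ref{prop:delete} gives $\chi(U_s)\leq C(L^3+KN/k_s)$. These steps
contribute at most
\[
 CL^{9/2}+C\sum_{k=2^iKN^{1/2},\ i\geq0}\frac kN\Bigl(\frac{KN}k\Bigr)^{3/2}
 \leq CKN^{1/4}.\qedhere
\]
\end{proof}

\subsubsection{The Poincar\'e inequality}

We now add up the martingale increments. A related passage from
single-coordinate flows to a Poincar\'e inequality was used for matchings by
\citet{CFJMYZ25}.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $f$ be a function of the spins and set $F=\E(f\mid\omega)$. Since
$\Var(f)=\cE(f)+\Var(F)$, it suffices to prove that
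$\Var(F)\leq C\tau\cE(f)$.

For distinct clusters, write
$\hat f(\cC,\cC')=\E(f\varepsilon_\cC\varepsilon_{\cC'}\mid\omega)$. Merging
$\cC$ and $\cC'$ multiplies the law of the signs by
$1+\varepsilon_\cC\varepsilon_{\cC'}$. Hence $\nabla_eF=\hat f(\cC,\cC')$ when
$e$ joins $\cC$ to $\cC'$. Let $\Delta(\cC)$ be the sum of
$\hat f(\cC,\cC')^2$ over the clusters $\cC'$ explored after $\cC$. Bessel's
inequality gives
\begin{equation}\label{eq:bessel}
 \sum_\cC\Delta(\cC)\leq\Var(f\mid\omega).
\end{equation}
Let $\partial_t$ be the set of edges between $\cK_t$ and $U_t\setminus\cK_t$
that have not been revealed before step $t$. For $e\in\partial_t$, let
$j_t(e)$ be the number of edges of $\partial_t$ that lead to the same cluster
as $e$. These are $\partial\cK$ and $j(e)$ for the contracted multigraph, and
\begin{equation}\label{eq:Delta}
 \sum_{e\in\partial_t}\frac{(\nabla_eF)^2}{j_t(e)}\leq\Delta(\cK_t).
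\end{equation}
The exploration determines $F$, and $\Var_t(\omega_a)\geq p(1-p)/2\geq c$.
Orthogonality of martingale increments gives
\begin{equation}\label{eq:mart}
 \Var(F)=\E\sum_t\sum_{a\in\mathsf A_t}q_t(a)
 \frac{\Cov_t(F,\omega_a)^2}{\Var_t(\omega_a)}
 \leq C\,\E\sum_t\sum_{a\in\mathsf A_t}q_t(a)\Cov_t(F,\omega_a)^2.
\end{equation}

\emph{Splitting the weights.}
Fix a step $t$ and take the weights $w_a(e)$ of Lemma~\ref{lem:flow}. The
indices $a,b$ range over $\mathsf A_t$, and $e$ ranges over $\partial_t$. By
\eqref{eq:column} and \eqref{eq:smooth},
$\sum_aw_a(e)\leq C(\bar m_t+\sum_b\Gamma(x_b,v_e))$. Divide $w_a(e)$ in
proportion to the terms on the right. This gives
$w_a=w_{a,0}+\sum_bw_{a,b}$ with
\begin{equation}\label{eq:split}
 \sum_aw_{a,0}(e)\leq C\bar m_t,\qquad
 \sum_aw_{a,b}(e)\leq C\Gamma(x_b,v_e).
\end{equation}
By \eqref{eq:flow}, $|\Cov_t(F,\omega_a)|\leq I_{t,a}+I'_{t,a}$, where
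\[
 I_{t,a}=\E_t\sum_ew_{a,0}(e)|\nabla_eF|,\qquad
 I'_{t,a}=\E_t\sum_{e,b}w_{a,b}(e)|\nabla_eF|.
\]
Set $\rho_{a,0}=\E_t\sum_ew_{a,0}(e)j_t(e)$ and
$\rho_{a,b}=\E_t\sum_ew_{a,b}(e)j_t(e)$. We claim that
\begin{equation}\label{eq:rows}
 \sum_a\rho_{a,0}\leq R:=CN\bar m_t^2,\qquad
 \sum_a\rho_{a,b}\leq\Lambda:=CL^6\quad\text{for every }b.
\end{equation}
Each $x_a$ has $m^t_{x_a}\geq\tanh\bc$, so $H_t\leq CN\bar m_t$.
Lemma~\ref{lem:contact} now gives
$\E_t\sum_ej_t(e)\leq C(H_t+2dN\bar m_t)\leq CN\bar m_t$, which proves the
first bound. For the second, condition on $\cK_t$. The edges inside
$U_t\setminus\cK_t$ then have the free FK law, so \eqref{eq:phi} bounds the
conditional mean of each $j_t(e)$ by $CL^3$. It remains to use
\eqref{eq:split} and $\sum_e\Gamma(x_b,v_e)\leq CL^3$.

\emph{Choice of $q_t$.}
Let $(r_a)$ solve
\[
 r_a=1+\frac{H_t\rho_{a,0}}R+\frac1{2\Lambda}\sum_b\rho_{a,b}r_b.
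\]
The matrix $(\rho_{a,b}/2\Lambda)$ has column sums at most $1/2$. Its Neumann
series gives a solution with $r_a\geq1$ and $\sum_ar_a\leq4H_t$. It follows
that $H_t/4\leq\sum_ar_a^{-1}\leq H_t$. Choose $q_t(a)$ proportional to
$r_a^{-1}$. This law is $\mathcal F_t$-measurable, and
\begin{equation}\label{eq:q}
 \frac1{H_tr_a}\leq q_t(a)\leq\frac4{H_tr_a}.
\end{equation}

\emph{The local part.}
We have $\sum_b\rho_{a,b}r_b\leq2\Lambda r_a$. By Cauchy--Schwarz,
\[
 (I'_{t,a})^2\leq2\Lambda r_a\,
 \E_t\sum_{e,b}\frac{w_{a,b}(e)}{r_b}\,\frac{(\nabla_eF)^2}{j_t(e)}.
\]
Using \eqref{eq:split} and both inequalities in \eqref{eq:q}, we obtain
\[
 \sum_aq_t(a)(I'_{t,a})^2
 \leq C\Lambda\,\E_t\sum_{e,b}q_t(b)\Gamma(x_b,v_e)\frac{(\nabla_eF)^2}{j_t(e)}
 =C\Lambda\,\E_t\sum_e\Gamma(x_{a_t},v_e)\frac{(\nabla_eF)^2}{j_t(e)}.
\]
To sum over $t$, fix a cluster $\cC$ and a later cluster $\cC'$. All edges
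between them are revealed while $\cC$ is explored. List them as
$e_1,e_2,\ldots$ in the reverse of the order in which they are revealed.
Whenever $e_i\in\partial_t$, we have $j_t(e_i)\geq i$. Each vertex equals
$x_{a_t}$ for at most $2d$ steps, so $\sum_t\Gamma(x_{a_t},v)\leq CL^3$ for
every $v$. The total coefficient of $\hat f(\cC,\cC')^2$ is therefore at most
$C\Lambda L^3\sum_i1/i$. By \eqref{eq:bessel},
\begin{equation}\label{eq:local}
 \E\sum_t\sum_aq_t(a)(I'_{t,a})^2\leq CL^9(\log N)\,\cE(f).
\end{equation}

\emph{The constant part.}
Split the expectation defining $I_{t,a}$ according to whether
$\Theta_t\leq\tau$. We always have
$\sum_ew_{a,0}(e)|\nabla_eF|\leq CN\Delta(\cK_t)^{1/2}$. Cauchy--Schwarz and
Lemma~\ref{lem:cost} give
\[
 I_{t,a}^2\leq2\rho_{a,0}\,\E_t\Bigl[\one_{\{\Theta_t\leq\tau\}}
 \sum_ew_{a,0}(e)\frac{(\nabla_eF)^2}{j_t(e)}\Bigr]
 +\frac CN\,\E_t\Delta(\cK_t).
\]
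By \eqref{eq:q}, $q_t(a)\rho_{a,0}\leq4R/H_t^2$. Hence \eqref{eq:split} and
\eqref{eq:Delta} yield
\[
 \sum_aq_t(a)I_{t,a}^2\leq
 C\,\E_t\Bigl[\bigl(\theta_t\one_{\{\Theta_t\leq\tau\}}+N^{-1}\bigr)
 \Delta(\cK_t)\Bigr].
\]
Over the steps of any one cluster, the sum of
$\theta_t\one_{\{\Theta_t\leq\tau\}}$ is at most $\tau$. To see this, start
from the first step at which the indicator equals one. By \eqref{eq:bessel},
\begin{equation}\label{eq:constant}
 \E\sum_t\sum_aq_t(a)I_{t,a}^2\leq C(\tau+d)\,\cE(f).
\end{equation}
Since $L^9\log N\leq N^{1/4}$, inserting \eqref{eq:local} and
\eqref{eq:constant} into \eqref{eq:mart} completes the proof.
\end{proof}

\subsection{Lower bound}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $\beta=\bc$ and $\ell=\frac12(\E M^2)^{1/2}$. By \eqref{eq:critical},
$\ell$ has order $N^{3/4}$. We show that $f=(|M|-\ell)_+$ satisfies
\begin{equation}\label{eq:test}
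 \Var(f)\geq cN^{3/2},\qquad \cE(f)\leq CN^{5/4}(\log N)^{1/2}.
\end{equation}

\emph{The variance.}
Let $\beta'=\bc-bN^{-1/2}$. For a large constant $b$, \eqref{eq:amplitude} and
Chebyshev's inequality give $\mu_{\beta'}(|M|\leq\ell)\geq1/2$. Let $Z(\beta)$
be the partition function on $\T$. The Lebowitz inequality, recalled in
\eqref{eq:U4} below, and \eqref{eq:critical} give
$(\log Z)''\leq CN\sum_yG_\T(0,y)^2\leq CN$ on $[0,\bc]$. Hence
\[
 \E\Bigl(\frac{d\mu_{\beta'}}{d\mu_{\bc}}\Bigr)^2
 =\frac{Z(2\beta'-\bc)Z(\bc)}{Z(\beta')^2}\leq C.
\]
By Cauchy--Schwarz, $\Pp(f=0)\geq c$. The triangle inequality in $L^2$ gives
$\E f^2\geq\ell^2$. Thus $\Var(f)\geq\Pp(f=0)\E f^2\geq cN^{3/2}$.

\emph{Reduction to the largest cluster.}
Let $\cC_1$ be a largest cluster, chosen by a fixed rule. Let $M'$ be the total
spin outside $\cC_1$, and set
$V=\E(M'^2\mid\omega)=\sum_{\cC\ne\cC_1}|\cC|^2$. Since
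$|f-(|\cC_1|-\ell)_+|\leq|M'|$, we have $\Var(f\mid\omega)\leq V$. If
$|\cC_1|<\ell/2$, then $f=0$ unless $|M'|>\ell/2$. Therefore
\begin{equation}\label{eq:Ef}
 \cE(f)\leq\E\bigl[V\one_{\{|\cC_1|\geq\ell/2\}}\bigr]+N^2\,\Pp(|M'|>\ell/2).
\end{equation}
Given that a set $A$ is a cluster, the spins outside $A$ follow the zero-field
model on $\T\setminus A$. We use this fact for both terms.

\emph{The first term.}
It is at most
\begin{equation}\label{eq:first}
 \sum_{A:\,|A|\geq\ell/2}\Pp(A\text{ is a cluster})\,N\chi(\T\setminus A).
\end{equation}
For $\psi\geq0$, we have
$\E(e^{\psi\cdot\sigma}\mid\omega)\geq\frac12\max_\cC\exp(\sum_{y\in\cC}\psi_y)$.
Apply \eqref{eq:GHS} and \eqref{eq:gGg} with $h=0$ and $\psi=r\,g(x,\cdot)$,
and take a union bound over $x$. With probability at least $1-N^{-3}$, every
cluster satisfies the hypothesis of Proposition~\ref{prop:delete} with
$K=C(\log N)^{1/2}$. The sets that violate it contribute at most $1$ to
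\eqref{eq:first}. The other sets have $\chi(\T\setminus A)\leq CKN^{1/4}$. The
mean number of clusters of size at least $\ell/2$ is at most
$4\E M^2/\ell^2=16$. Hence \eqref{eq:first} is at most $CKN^{5/4}$.

\emph{The second term.}
Let $n=N^{3/5}$. If $|A|\geq n$, then \eqref{eq:crude} gives
$N\chi(\T\setminus A)\leq CL^3N^{7/5}$. Summing over clusters and applying
\eqref{eq:GHS}, we get
\[
 \Pp(|M'|>\ell/2,\ |\cC_1|\geq n)\leq2N\exp(-cL^{-3}N^{1/10}).
\]
For the remaining case, use $\cosh u\geq e^{u^2/3}$ on $[0,1]$ and
\eqref{eq:critical}:
\[
 \E\bigl[e^{V/(3n^2)}\one_{\{|\cC_1|<n\}}\bigr]
 \leq\E\prod_\cC\cosh(|\cC|/n)=\E e^{M/n}\leq e^{CN^{1/5}}.
\]
Thus $\Pp(|\cC_1|<n,\ V>CN^{7/5})\leq e^{-N^{1/5}}$ for a larger $C$. When
$V\leq CN^{7/5}$, Hoeffding's inequality gives
$\Pp(|M'|>\ell/2\mid\omega)\leq2e^{-cN^{1/10}}$. The second term in
\eqref{eq:Ef} therefore tends to zero, and \eqref{eq:test} follows.
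\end{proof}

\subsection{Proofs of the static estimates}\label{sec:static}

We use the following known results. First, consider a zero-field Ising model
with arbitrary nonnegative couplings and two-point function $G$. Its fourth
cumulant $U_4$ satisfies
\begin{equation}\label{eq:U4}
 0\leq-U_4(x,y,u,v)\leq2\sum_zG(x,z)G(y,z)G(u,z)G(v,z);
\end{equation}
see \citet{Leb74} and \citet{Aiz82}. If the symmetric matrix of couplings
varies with derivative $W$, then
\begin{equation}\label{eq:Gprime}
 G'(x,y)=(GWG)(x,y)+\frac12\sum_{u,v}W(u,v)U_4(x,y,u,v).
\end{equation}

Second, let $D$ be the transition matrix of simple random walk, with Fourier
transform $\hat D(k)=d^{-1}\sum_i\cos k_i$. The infrared bound of \citet{FSS76}
states that
\begin{equation}\label{eq:IR}
 0\leq\hat G_{\T,\beta}(k)\leq\frac1{2d\beta(1-\hat D(k))}\qquad(k\ne0).
\end{equation}
This is where $L$ must be even. The same bound holds on $\Z^d$ for
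$\beta<\bc$. We also recall that $2d\bc\geq1$.

Third, let $d>4$. \citet{AF86} proved that the magnetization of $\Z^d$ at $\bc$
in a constant field $s>0$ is at most $Cs^{1/3}$. \citet{LPS25} proved that
$\chi_\beta$ is at most the susceptibility $\chi^\infty_\beta$ of $\Z^d$, and
that $\chi_{\bc}\geq cN^{1/2}$.

\subsubsection{Critical bounds}

The comparison of magnetizations below adapts the exploration and switching
argument of \citet{LPS25}, formulated for general graph coverings by
\citet{LSXX26}, to a model with an external field. Recall that a current
$\mathbf n$ assigns a nonnegative integer to each edge and has weight
$\prod_eJ_e^{\mathbf n(e)}/\mathbf n(e)!$, where $J_e$ is the coupling. Its
sources are the vertices with odd total current. A field is represented by
edges to a ghost vertex $\mathfrak g$. If $Z^S$ is the total weight of the
currents with source set $S$, then
$\langle\sigma_x\rangle=Z^{\{x,\mathfrak g\}}/Z^\varnothing$.

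\begin{proof}[Proof of Proposition~\ref{prop:critical}]
\emph{Subcritical susceptibility.}
With integrals taken against normalized Lebesgue measure on $[-\pi,\pi]^d$,
\begin{equation}\label{eq:Id}
 I_d:=\int\frac{|\hat D|}{(1-\hat D)^2}
 \leq(2d)^{-1/2}\Bigl(\int(1-\hat D)^{-4}\Bigr)^{1/2}
 \xrightarrow[d\to\infty]{}0.
\end{equation}
Indeed, the last integral is finite for $d\geq9$ and is nonincreasing in $d$
by Jensen's inequality. On $\Z^d$, \eqref{eq:IR} gives $(GDG)(0,0)\leq4I_d$ for
$1/(4d)\leq\beta<\bc$, and hence for all $\beta<\bc$. By \eqref{eq:U4} and
\eqref{eq:Gprime}, for large $d$,
\[
 \partial_\beta\chi^\infty_\beta\geq2d(1-4I_d)(\chi^\infty_\beta)^2
 \geq d(\chi^\infty_\beta)^2.
\]
Integrating up to $\bc$ gives $1/\chi^\infty_\beta\geq d(\bc-\beta)$, as in
\citet{Aiz82}. This proves \eqref{eq:amplitude}.

\emph{Torus-to-lattice comparison in a field.}
Let $m(s)=\langle\sigma_0\rangle_{\T,\bc,s}$ for a constant field $s>0$. Let
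$Q\subset\Z^d$ be the box of radius $N+1$, with the same couplings and field.
Let $\pi:Q\to\T$ be the projection, with $\pi\mathfrak g=\mathfrak g$. Take a
sourceless current $\mathbf m$ on $Q$ and a current $\mathbf n$ on $\T$ with
sources $\{0,\mathfrak g\}$. Call an edge $e$ of $Q\cup\{\mathfrak g\}$ occupied
if $\mathbf m(e)+\mathbf n(\pi e)>0$.

Start with $X=\{0\}$. Repeatedly query the first unqueried edge that joins $X$
either to $\mathfrak g$ or to a vertex $y$ with $\pi y\notin\pi X$. If it is
occupied, stop in the first case and add $y$ to $X$ in the second. The map
$\pi$ is injective on $X$ and on the queried edges. The exploration must reach
$\mathfrak g$. Otherwise $\mathbf n$ would vanish on all edges leaving $\pi X$,
although $\pi X$ contains exactly one source. We thus obtain a path $\gamma$ of
occupied queried edges from $0$ to $\mathfrak g$.

Fix the answers to the queries, the totals
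$k_e=\mathbf m(e)+\mathbf n(\pi e)\geq1$ for $e\in\gamma$, and the values of
$\mathbf m$ off $\gamma$ and of $\mathbf n$ off $\pi\gamma$. Every splitting of
the totals gives the same answers. The even and odd binomial coefficients
$\binom{k_e}{i}$ have equal sums. Hence reversing the parities of both currents
along $\gamma$ preserves the total weight, and it moves the two sources from
$\mathbf n$ to $\mathbf m$. Summing gives
$Z_Q^\varnothing Z_\T^{\{0,\mathfrak g\}}
\leq Z_Q^{\{0,\mathfrak g\}}Z_\T^\varnothing$. By the Griffiths inequalities,
$m(s)$ is at most the magnetization of $\Z^d$, so
\begin{equation}\label{eq:isotherm}
 m(s)\leq Cs^{1/3}.
\end{equation}

\emph{Consequences.}
Integrating \eqref{eq:isotherm} gives the last bound in \eqref{eq:critical}.
Since $\langle e^{sM}\rangle\geq1+s^2N\chi(\T)/2$, the choice $s=N^{-3/4}$
gives $\chi(\T)\leq CN^{1/2}$. The lower bound on $\chi(\T)$ was recalled
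above. Parseval's identity and \eqref{eq:IR} give
$\sum_yG_\T(0,y)^2\leq\chi(\T)^2/N+C\leq C$.

For \eqref{eq:cube}, enlarge $U$ to $\T$ and add a constant field $s$ to $h$.
The GHS inequality gives
\[
 N\bar m\leq Nm(s)+m'(s)\|h\|_1\leq Nm(s)+\frac{m(s)}s\|h\|_1.
\]
Take $s=\|h\|_1/N$ and apply \eqref{eq:isotherm}.
\end{proof}

\subsubsection{Local and constant parts}

\begin{proof}[Proof of Proposition~\ref{prop:smooth}]
Choose $\beta_2<\bc$ with $\chi_{\beta_2}=L^3$, and write
$G_2=G_{\T,\beta_2}$. We first prove
\begin{equation}\label{eq:simon}
 m\leq G_2\bigl(h+2d(\bc-\beta_2)Dm\bigr).
\end{equation}
This is an inequality of Simon--Lieb type; compare \citet{DMPS26}. Split each
edge in $U$ into a black edge with coupling $\beta_2$ and a red edge with
coupling $\bc-\beta_2$. Color the ghost edges red. Let $\mathbf n_1$ be a
current with sources $\{x,\mathfrak g\}$, and let $\mathbf n_2$ be a sourceless
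current on the black edges. The component of $x$ in the black part of
$\mathbf n_1+\mathbf n_2$ contains exactly one source. Thus some red edge
$(u,v)$ leaves it and has $\mathbf n_1(uv)\geq1$. Remove one unit of current
from this edge and apply the switching lemma on the black subgraph
\citep[Lemma~2.2]{ADS15}. We obtain
\[
 Z^{\{x,\mathfrak g\}}Z_{\mathrm{black}}^\varnothing
 \leq\sum_{(u,v)\text{ red},\ u\in U}J_{uv}\,
 Z^{\{v\}\sd\{\mathfrak g\}}Z_{\mathrm{black}}^{\{x\}\sd\{u\}}.
\]
Dividing by $Z^\varnothing Z_{\mathrm{black}}^\varnothing$ and using
$G_{U,\beta_2}\leq G_2$ gives \eqref{eq:simon}.

The matrix $T=L^{-3}G_2D$ is symmetric, stochastic and translation invariant.
By \eqref{eq:amplitude} and \eqref{eq:simon}, $m\leq G_2h+2Tm$. By
\eqref{eq:IR}, $|\hat T(k)|\leq C/L$ for $k\ne0$, so every entry of $T^d$ is at
most $C/N$. Iterating $d$ times proves the first bound in \eqref{eq:smooth},
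with
\[
 \Gamma=\sum_{i=0}^{d-1}(2T)^iG_2.
\]
For the other two bounds, take $h=\epsilon\one_{\{y\}}$ and $h=\epsilon\one_U$,
divide by $\epsilon$, and let $\epsilon\downarrow0$.
\end{proof}

\subsubsection{Susceptibility after deletion}

We start from a subcritical homogeneous model, raise all couplings, and weaken
the edges at $A$ by the same total amount. We show that the two-point function
changes little along this path.

\begin{proof}[Proof of Proposition~\ref{prop:delete}]
Let $U=\T\setminus A$ and $\chi_*=bKN/|A|$, where $b\geq4$ is a large constant
depending on $d$. By \eqref{eq:smooth}, it suffices to show that
$\|G_U\|\leq C\chi_*$. If $\chi_*>N^{1/2}/(28d)$, this follows from
\eqref{eq:critical}, so assume the contrary. Set $\beta_1=\bc-N^{-1/2}$. We
will prove that
\begin{equation}\label{eq:goal}
 \|G_{U,\beta_1}\|\leq7\chi_*.
\end{equation}
This is enough. Indeed, \eqref{eq:U4} and \eqref{eq:Gprime} give
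$0\leq\partial_\beta G_{U,\beta}\leq2d\,G_{U,\beta}DG_{U,\beta}$ entrywise, and
therefore $\|G_U\|^{-1}\geq(7\chi_*)^{-1}-2dN^{-1/2}\geq(14\chi_*)^{-1}$.

\emph{A path of couplings.}
If $\chi_*\geq\chi_{\beta_1}$, then \eqref{eq:goal} is immediate. Otherwise,
choose $\beta_*<\beta_1$ with $\chi_{\beta_*}=\chi_*$. Note that $K\geq1$ and
$\chi_*\geq4$. By \eqref{eq:amplitude}, $\bc-\beta_*\leq1/(d\chi_*)$, and in
particular $\beta_*\geq1/(4d)$. For $u\sim v$, set
\[
 W(u,v)=(\beta_1-\beta_*)
 \Bigl(1-\frac N{2|A|}\bigl(\one_A(u)+\one_A(v)\bigr)\Bigr),
\]
and set $W(u,v)=0$ otherwise. The entries of $W$ sum to zero. For
$0\leq s\leq1$, the couplings $\beta_*+sW(u,v)$ lie in $[0,\beta_1]$, because
$W(u,v)\geq-1/(db)$. Let $G^s$ be the corresponding two-point function. At
$s=1$ the couplings inside $U$ equal $\beta_1$. Writing
$\bar G=G_{\T,\beta_1}$, we have $G_{U,\beta_1}\leq G^1$ and $G^s\leq\bar G$
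entrywise.

\emph{A weighted norm.}
Let $\delta=(\bar GD\bar G)(0,0)$. By \eqref{eq:IR}, \eqref{eq:amplitude} and
convergence of Riemann sums, for large $L$,
\begin{equation}\label{eq:delta}
 \delta\leq\chi_{\beta_1}^2/N+5I_d\leq d^{-2}+5I_d.
\end{equation}
The matrix $S(z,u)=\delta^{-1}\bar G(u,z)(D\bar G)(u,z)$ is stochastic and
translation invariant. Define functions on $\T$ by
\[
 \alpha=\frac1{\chi_*}\Bigl(1+\frac N{|A|}\one_A\Bigr),\qquad
 \varphi=\alpha+D\alpha+S\alpha.
\]
Let $\Phi$ be the diagonal matrix with entries $\varphi$, and set
$\|X\|_\varphi=\|\Phi^{1/2}X\Phi^{1/2}\|$. We have
\begin{equation}\label{eq:W}
 |W(u,v)|\leq\bigl(\alpha(u)+\alpha(v)\bigr)D(u,v).
\end{equation}
Thus $\sum_v|W(u,v)|\leq\varphi(u)$, and the Schur test gives
$\|\Phi^{-1/2}W\Phi^{-1/2}\|\leq1$. Consequently,
\begin{equation}\label{eq:product}
 \|XWY\|_\varphi\leq\|X\|_\varphi\|Y\|_\varphi.
\end{equation}
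By \eqref{eq:W}, we also have
$\sum_{u,v}|W(u,v)|\bar G(u,z)\bar G(v,z)\leq2\delta(S\alpha)(z)$. It follows
from \eqref{eq:U4} and \eqref{eq:Gprime} that
$|\partial_sG^s-G^sWG^s|\leq2\delta\,G^s\Phi G^s$ entrywise. Hence
\begin{equation}\label{eq:error}
 \|\partial_sG^s-G^sWG^s\|_\varphi\leq2\delta\|G^s\|_\varphi^2.
\end{equation}

\emph{The initial condition.}
Let $\Pi$ be the matrix with all entries equal to $\chi_*/N$. Then
$\Pi W\Pi=0$, and $\|\Pi\|_\varphi=6$ because $\sum_x\varphi(x)=6N/\chi_*$. Let
$\Sigma$ be the matrix with Fourier transform
$(1-\hat D(k))^{-1}\one_{\{k\ne0\}}$. By \eqref{eq:IR},
$0\leq G^0-\Pi\leq2\Sigma$ as quadratic forms. We use the standard bounds
\[
 \|\Sigma\|\leq CL^2,\qquad |\Sigma(x,y)|\leq Cg(x,y).
\]
The second follows from
$\Sigma(x,y)=\int_0^\infty(e^{t(D-I)}(x,y)-N^{-1})\,dt$, using the heat kernel
bound for $t\leq L^2$ and the spectral gap for $t\geq L^2$.

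The quantity $\|\Sigma\|_\varphi=\|\Sigma^{1/2}\Phi\Sigma^{1/2}\|$ is sublinear
in $\varphi$ and is unchanged when $\varphi$ is translated. Since $\varphi$ is a
sum of three averages of translates of $\alpha$,
\[
 \|\Sigma\|_\varphi\leq\frac3{\chi_*}\Bigl(\|\Sigma\|
 +\frac N{|A|}\max_{x\in A}\sum_{y\in A}|\Sigma(x,y)|\Bigr)
 \leq\frac{CL^2}{\chi_*}+\frac Cb\leq\frac Cb.
\]
In the last step we used $K\geq|A|\min g\geq c|A|L^{2-d}$. Thus
$\|G^0-\Pi\|_\varphi\leq C/b$.

\emph{Conclusion.}
Let $y(s)=\|G^s-\Pi\|_\varphi$. Since $\Pi W\Pi=0$, we have
$G^sWG^s=(G^s-\Pi)WG^s+\Pi W(G^s-\Pi)$. By \eqref{eq:product} and
\eqref{eq:error},
\[
 y(s)\leq y(0)+\int_0^s\bigl(y(y+12)+2\delta(y+6)^2\bigr).
\]
As long as $y\leq1$, the integrand is at most $13y+98\delta$, and Gronwall's
inequality gives $y(s)\leq e^{13}(C/b+98\delta)$. By \eqref{eq:Id} and
\eqref{eq:delta}, we can choose $d_0$, and then $b$, so that this is less than
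$1$. Hence $y(1)\leq1$ and $\|G^1\|_\varphi\leq7$. Since
$\varphi\geq1/\chi_*$, we conclude that $\|G^1\|\leq7\chi_*$, which proves
\eqref{eq:goal}.
\end{proof}

\end{document}
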